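\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\title{\bf Classification of translating surfaces for powers of the Gauss curvature between $1/4$ and $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}\quad
We classify the complete convex surfaces in $\R^3$ that translate under the flow by $K^\gamma$, where $K$ is the Gauss curvature and $\frac14<\gamma\le\frac12$. Equivalently, we find all entire convex solutions of
$$\det D^2v=(1+|y|^2)^{-\alpha/2}\quad\text{in }\R^2,\qquad \alpha\in(0,2].$$
No symmetry or growth is assumed. A translator is determined by its second fundamental form at the tip. For $\gamma\le\frac13$ all translators are entire graphs. For $\gamma>\frac13$ the only entire graph is the rotationally symmetric one, and the others correspond one to one to strips.

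\section{Introduction}

This paper concerns convex solutions of the Monge--Amp\`ere equation
\begin{equation}\label{eq}
\det D^2u=(1+|\nabla u|^2)^{\alpha/2}\quad\text{in }\Omega\subset\R^2,\qquad u\to+\infty\quad\text{at }\partial\Omega,
\end{equation}
where the open convex set $\Omega$ is one of the unknowns and may be the whole plane. We call a smooth convex solution a \emph{translator}. Its graph is a complete surface which moves vertically with unit speed under the flow by $K^\gamma$, where
$$\alpha=4-1/\gamma.$$
Up to a rigid motion and a dilation, every complete smooth convex surface of positive curvature that translates under this flow is such a graph.

The translators are known in three ranges of $\gamma$. For $\gamma=\frac14$ they are the paraboloids, by J\"orgens' theorem \cite{J}. For $\gamma>\frac12$, Urbas \cite{U} showed that they correspond to bounded convex domains of a fixed area; here one has to allow flat sides, see \cite{CDL}. The range $0<\gamma<\frac14$ was settled by Choi, Choi and Kim \cite{CCK}.

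For $\frac14<\gamma\le\frac12$, that is $\alpha\in(0,2]$, there is a rotationally symmetric entire solution \cite{U}, which we call the bowl. Jian and Wang \cite{JW} constructed infinitely many other examples when $\gamma<\frac12$, by solving the Legendre dual equation. To our knowledge no classification was available for any $\gamma$ in this range. There are two obstacles. The dual density $(1+|y|^2)^{-\alpha/2}$ is not doubling on convex sets when $\alpha\ge1$. Also, as we shall see, the bowl is the only solution whose large level sets remain comparable to disks, so one cannot expand the general solution around a self-similar profile as in \cite{CCK}.

Our first result gives the classification in the whole remaining range.

\begin{thm}\label{T1}
Let $\alpha\in(0,2]$. Every translator has a unique minimum point, and $\det D^2u=1$ there. For each positive definite symmetric matrix $M$ with $\det M=1$ there is exactly one translator with
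$$u(0)=0,\qquad \nabla u(0)=0,\qquad D^2u(0)=M.$$
It is invariant under all orthogonal transformations that commute with $M$.
\end{thm}

Thus J\"orgens' description of the solutions persists up to $\gamma=\frac12$. Modulo rigid motions the translators form a half-line, parametrized by the ratio of the principal curvatures at the tip, and the bowl is its endpoint. Together with \cite{J,U,CCK}, this completes the classification of translating surfaces for all positive powers of the Gauss curvature.

Next we identify the domains. Their shape changes at $\gamma=\frac13$.

\begin{thm}\label{T2}
\begin{enumerate}
\item[i)] If $\alpha\in(0,1]$, then $\Omega=\R^2$ for every translator.
\item[ii)] If $\alpha\in(1,2]$, then $\Omega$ is the plane or a strip between two parallel lines. Each of these domains carries exactly one translator up to translations. In particular, every entire solution of \eqref{eq} is a translate of the bowl.
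\end{enumerate}
\end{thm}

Part ii) is the counterpart of Urbas' theorem, with strips in place of bounded domains. It also parallels the results of Wang \cite{W} and of Hoffman, Ilmanen, Mart\'in and White \cite{HIMW} for the mean curvature flow.

Our starting point is the method by which Savin and Zhang \cite{SZ} localized the boundary sections of solutions to $\det D^2u\sim d_{\partial\Omega}^{-\alpha}$. In their setting the volume of a section is no longer a power of its height. They replace this fact by a weighted volume estimate, and then follow the axes of the sections from one height to the next. They obtain a Liouville theorem by applying the linearized operator to derivatives of the solution and rescaling at infinity. We use these ideas for the sections of large height, where the weight is a negative power of the gradient. The alternative between round and very eccentric sections goes back to Daskalopoulos and Savin \cite{DS}.

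The new step is to use the eccentric solutions as comparison functions. We show that the large level curves of an \emph{arbitrary} translator meet those of a generically rotated eccentric one in at most four points. This rules out second order contact, and no asymptotic expansion is needed. The passage from four crossings to the absence of contact is Rad\'o's classical nodal argument. Related uses of nodal counting and of comparison families appear in \cite{HIMW,GM}. This step is two-dimensional, and we make no claim in higher dimensions.

In Section 2 we fix notation, pass to the Legendre transform, and state the dual form of Theorem \ref{T1} (Theorem \ref{T3}) together with a Liouville theorem (Theorem \ref{T4}). The latter is proved in Section 3. Sections 4 and 5 contain the proof of Theorem \ref{T3}, and Section 6 that of Theorem \ref{T2}.

\section{Statement of main results}

From now on $\alpha\in(0,2]$. We set
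$$f(y):=(1+|y|^2)^{-\alpha/2},\qquad d\mu:=f\,dy,\qquad m(r):=\int_0^r s(1+s^2)^{-\alpha/2}ds,$$
so that $\mu(B_r)=2\pi m(r)$. Note that $m(r)\to\infty$ as $r\to\infty$, and
\begin{equation}\label{doub}
m(tr)\le t^2m(r)\quad\text{for }t\ge1.
\end{equation}
For $h>0$ we define the length $\rho=\rho(h)$ by
$$\rho^2=m(h/\rho).$$
For large $h$ we have $\rho\sim h^{\frac{2-\alpha}{4-\alpha}}$ if $\alpha<2$, and $\rho^2\sim\log h$ if $\alpha=2$. Here $A\sim B$ means that $A/B$ lies between two positive constants. The polar of a bounded convex set $K\ni0$ is $K^\circ:=\{y:\sup_{x\in K}x\cdot y<1\}$.

We use the following standard facts about convex Aleksandrov solutions of $\det D^2v=g$ in the plane, see \cite{F}.
\begin{enumerate}
\item[(R1)] If $g$ is smooth and positive, then $v$ is strictly convex and smooth, and it is analytic if $g$ is. If such solutions converge locally uniformly and their right hand sides converge smoothly to a positive function, then the solutions converge smoothly on compact sets. The Dirichlet problem with constant data in an ellipse has a unique solution, which depends continuously on the ellipse.
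\item[(R2)] Suppose $v\ge v(0)=0$, the set $\Sigma=\{v<h\}$ is compactly contained in the domain, and $\Lambda^{-1}\le g\le\Lambda$ in $\Sigma$. Then $|\Sigma|\sim h$. If in addition $h=1$, $B_{1/2}\subset\Sigma\subset B_2$ and $|\nabla g|\le\Lambda$, then $C^{-1}I\le D^2v(0)\le CI$. The constants depend only on $\Lambda$.
\end{enumerate}

By an \emph{entire solution} we mean a convex solution of
\begin{equation}\label{dual}
\det D^2v=f\quad\text{in }\R^2.
\end{equation}

\begin{lem}\label{Ldual}
The Legendre transform is a bijection between translators $u$, extended by $+\infty$ outside $\Omega$, and entire solutions $v$. The map $\nabla u:\Omega\to\R^2$ is a diffeomorphism with inverse $\nabla v$, and
\begin{equation}\label{push}
|A|=\mu(\nabla u(A))\quad\text{for all Borel sets }A\subset\Omega.
\end{equation}
\end{lem}

\begin{proof}
Let $u$ be a translator. By \cite[Theorem 26.5]{R}, $\nabla u$ is a diffeomorphism onto an open convex set, on which the Legendre transform solves $\det D^2v=f$. Suppose this set is not $\R^2$. After a rotation, $u_1$ is bounded above. Since $u\to\infty$ at $\partial\Omega$, after a translation $\Omega$ contains a half-strip $\{x_1\ge0,\ |x_2|\le2\delta\}$. There $u_1$ is bounded, because it increases with $x_1$. By convexity the limit of $u(x_1,x_2)/x_1$ as $x_1\to\infty$ does not depend on $x_2$. Comparing $u_2$ with difference quotients, we get $u_2=o(x_1)$ uniformly for $|x_2|\le\delta$. Hence $\nabla u([0,R]\times[-\delta,\delta])$ has area $o(R)$, which contradicts $\det D^2u\ge1$.

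Conversely, let $v$ be an entire solution. Its Legendre transform $u$ is lower semicontinuous and solves the equation in the open convex set $\Omega=\nabla v(\R^2)$. Suppose $u(x_0)<\infty$ at some $x_0\in\partial\Omega$, where we may assume that $e_1$ is an outer normal. Then $g:=v-x_0\cdot y$ is bounded below and $g_1\le0$. So $g$ is bounded in $\{y_1\ge0,\ |y_2|\le2\}$, and $g_2$ is bounded in $\{y_1\ge0,\ |y_2|\le1\}$. As $y_1\to\infty$, the function $g(y_1,\cdot)$ decreases to a finite convex function, uniformly on $[-1,1]$. By convexity $g_1=o(1/y_1)$ uniformly for $|y_2|\le1$. Therefore $\nabla v([R,2R]\times[-1,1])$ has area $o(1/R)$. But this area is at least $cR^{1-\alpha}\ge c/R$, a contradiction.

Finally, \eqref{push} is the change of variables formula.
\end{proof}

Translations of the graph of $u$ correspond to adding affine functions to $v$. We say that $u$ and $v$ are \emph{normalized} if $u(0)=0$ and $\nabla u(0)=0$, or equivalently $v(0)=0$ and $\nabla v(0)=0$. In this case $D^2u(0)=D^2v(0)^{-1}$, and we write
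$$S_h=S_h(u):=\{u<h\}.$$
These sections are smooth, strictly convex and compactly contained in $\Omega$. The bowl corresponds to the radial solution with $v'(r)=\sqrt{2m(r)}$, and its domain is $\R^2$.

A normalized function is called \emph{symmetric} if it is even in each of the two variables. If $u$ is symmetric, the semi-axes $a=a(h)$ and $b=b(h)$ of $S_h$ are defined by $u(a,0)=u(0,b)=h$. Then
\begin{equation}\label{rhomb}
\{|x_1|/a+|x_2|/b<1\}\subset S_h\subset(-a,a)\times(-b,b).
\end{equation}

By Lemma \ref{Ldual} and the rotation invariance of the equation, Theorem \ref{T1} follows from the next statement.

\begin{thm}\label{T3}
For each $\lambda>0$ there is exactly one normalized entire solution $v^\lambda$ with
$$D^2v^\lambda(0)=\mathrm{diag}(\lambda,1/\lambda).$$
It is symmetric and depends continuously on $\lambda$ in $C^\infty_{loc}$. If $\lambda\ne\lambda'$, then $D^2v^\lambda(y)\ne D^2v^{\lambda'}(y)$ for all $y\in\R^2$.
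\end{thm}

The proof relies on the following Liouville theorem, which is false for $\alpha=0$.

\begin{thm}\label{T4}
Let $u$ be a symmetric translator. If $S_h\subset B_{C_0\rho(h)}$ for some constant $C_0$ and all large $h$, then $u$ is radial.
\end{thm}

\section{Proof of Theorem \ref{T4}}

We begin with the weighted volume estimate, which plays the role of \cite[Proposition 3.2]{SZ}. It requires neither symmetry nor a doubling property on arbitrary convex sets.

\begin{lem}\label{Lvol}
Let $u$ be a normalized translator and $h>0$. Let $z+E$ be the John ellipse of $S_h$, so that $E=-E$ and $z+E\subset\overline{S_h}\subset z+2E$. Then
\begin{equation}\label{vol}
\mu(hS_h^\circ)\le|S_h|\le16\,\mu(2hE^\circ)
\end{equation}
and, with an absolute constant $C$,
\begin{equation}\label{area}
|S_h|\le C\rho^2.
\end{equation}
Moreover, for each open arc $I$ of the unit circle there is $c(I)>0$ such that
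\begin{equation}\label{sector}
\sup\{x\cdot e:\ x\in S_h,\ e\in I\}\ge c(I)\,\rho.
\end{equation}
\end{lem}

\begin{proof}
If $y\in hS_h^\circ$, then $u-x\cdot y$ is positive on $\partial S_h$ and vanishes at $0$. Hence
\begin{equation}\label{polar}
hS_h^\circ\subset\nabla u(S_h),
\end{equation}
and \eqref{push} gives the first inequality in \eqref{vol}. For $x\in z+E/2$ and $\xi\in E/2$ we have $\nabla u(x)\cdot\xi\le u(x+\xi)-u(x)\le h$. So $\nabla u$ maps $z+E/2$ into the closure of $2hE^\circ$. Since $|S_h|\le16|E/2|$, the second inequality follows.

We have $|2hE^\circ|=4\pi^2h^2/|E|\le16\pi^2h^2/|S_h|$. As $f$ is radially decreasing, \eqref{vol} gives
$$|S_h|\le32\pi\,m\big(8h|S_h|^{-1/2}\big).$$
If $|S_h|\ge\rho^2$, the right hand side is at most $Cm(h/\rho)=C\rho^2$ by \eqref{doub}. This proves \eqref{area}.

For \eqref{sector} we may assume that $I$ has length $3\eta$ with $\eta\le\pi/4$. Suppose $x\cdot e\le\delta\rho$ for all $x\in S_h$ and $e\in I$, where $\delta\le1$. Let $\Gamma$ be the sector of points $y$ with $0<|y|<h/\rho$ and direction in the middle third of $I$. For $y\in\Gamma$ we have $x:=\nabla v(y)\in S_h$ by \eqref{polar}, and $x\cdot y\ge0$ by convexity. Let $e^\pm\in I$ be the rotations of $y/|y|$ by $\pm\eta$. Then $x\cdot e^++x\cdot e^-\ge0$, so $|x\cdot e^\pm|\le\delta\rho$ and $|x|\le C(\eta)\delta\rho$. Thus
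$$\eta\rho^2=\mu(\Gamma)=|\nabla v(\Gamma)|\le C(\eta)\delta^2\rho^2,$$
which bounds $\delta$ from below.
\end{proof}

We record a consequence of \eqref{vol}:
\begin{equation}\label{low}
S_h\subset B_R\quad\Longrightarrow\quad|S_h|\ge2\pi\,m(h/R).
\end{equation}

Now we prove Theorem \ref{T4}. In the rest of this section the constants may depend on $u$.

\medskip
{\bf Case 1:} $\alpha\in(0,2)$.

Let $\beta:=2-\alpha/2>1$. The hypothesis gives $u\ge c|x|^{\beta/(\beta-1)}$ for large $|x|$, hence $0\le v\le C(1+|y|^\beta)$. The rescalings
$$v_R(y):=R^{-\beta}v(Ry),\qquad \det D^2v_R=(R^{-2}+|y|^2)^{-\alpha/2},$$
are therefore locally bounded for $R\ge1$. By (R1), every sequence $R\to\infty$ has a subsequence along which $v_R$ converges smoothly in $\R^2\setminus\{0\}$. The limit $v_\infty$ is convex, even in each variable, and solves $\det D^2v_\infty=|y|^{-\alpha}$ away from $0$.

Since $v$ is even in $y_i$, the quotient $v_i/y_i$ is an average of $v_{ii}$. So it extends to a continuous positive function, and the same is true of
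$$\Theta:=\frac{v_2/y_2}{v_1/y_1}.$$
Define $\Theta_\infty$ from $v_\infty$ in the same way. Along the subsequences above, $\Theta(R\,\cdot)\to\Theta_\infty$ uniformly on the unit circle. It follows that $k:=\sup_{\R^2}\Theta$ is finite.

We claim that $k\le1$. Assume $k>1$. Let $L:=v^{ij}\partial_{ij}$ be the linearized operator, where $(v^{ij})=(D^2v)^{-1}$. From $Lv_i=\partial_i\log f$ we get
$$L(y_1v_2)=L(y_2v_1)=-\frac{\alpha y_1y_2}{1+|y|^2}.$$
Hence, for any $t>1$, in the quadrant $Q:=\{y_1,y_2>0\}$,
\begin{equation}\label{super}
L(t\,y_2v_1-y_1v_2)=-(t-1)\frac{\alpha y_1y_2}{1+|y|^2}<0.
\end{equation}
The function in parentheses equals $y_2v_1(t-\Theta)$ and vanishes on $\partial Q$.

The same computation applies to any limit $v_\infty$, with $|y|^2$ in the denominator. Thus $k\,y_2\partial_1v_\infty-y_1\partial_2v_\infty$ is a nonnegative strict supersolution in $Q$ which vanishes on the two open half-axes. It is positive in $Q$, and by Hopf's lemma its inner normal derivative is positive at $e_1$ and $e_2$. This means that $\Theta_\infty<k$ on the whole unit circle. Since this holds for every limit, there are $t\in(1,k)$ and $R_0$ such that $\Theta\le t$ outside $B_{R_0}$. By \eqref{super} and the maximum principle in $Q\cap B_{R_0}$, we get $\Theta\le t$ everywhere. This contradicts the definition of $k$.

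Exchanging the variables, we also obtain $1/\Theta\le1$. So $y_1v_2=y_2v_1$, and $v$ is radial.

\medskip
{\bf Case 2:} $\alpha=2$.

Here the rescaling above degenerates. We adapt Gage's argument for the curve shortening flow \cite{G1,G2}, applying it to a Minkowski integral of the sections. Assume that $u$ is not radial.

Let $H(\theta,h)$ be the support function of $S_h$. Let $r(\theta,h)$ be the value of $|\nabla u|$ at the point $x\in\partial S_h$ with outer normal $(\cos\theta,\sin\theta)$. Then $H_h=1/r$. In the coordinates $(\theta,h)$, the point $x$ has Jacobian $(H_{\theta\theta}+H)/r$ and the point $\nabla u(x)$ has Jacobian $rr_h$. So \eqref{push} reads
$$H_{\theta\theta}+H=\frac{r^2r_h}{1+r^2}=\partial_h(r-\arctan r).$$
Define
$$W(\theta,h):=\int_0^hH(\theta,s)\,ds,\qquad P:=W_{\theta\theta}+W.$$
Since $r\to0$ as $h\to0$, we obtain
\begin{equation}\label{Weq}
W_{hh}=1/r,\qquad P=r-\arctan r,\qquad\text{so that}\quad 0<P<r<P+\pi/2.
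\end{equation}
Thus $W(\cdot,h)$ is the support function of an origin-symmetric convex body $K_h$ with radius of curvature $P$. By convexity of $u$ we have $\frac h4S_h\subset K_h\subset h\overline{S_h}$.

We write $\av{\cdot}$ for the average in $\theta$ and use primes for derivatives in $h$. Set
$$p:=\av W=\av P,\qquad q:=\av{WP}^{1/2},\qquad z:=p/q\ge1.$$
The body $K_h$ has perimeter $2\pi p$ and area $\pi q^2$. The hypothesis of the theorem, together with \eqref{doub} and \eqref{low}, gives for large $h$
\begin{equation}\label{pq}
p\sim q\sim h\sqrt{\log h}.
\end{equation}
In particular $z$ is bounded. We will show that $z\to\infty$.

\emph{Step 1: $z\ge1+c/\log h$ for large $h$.}
The symmetric bilinear form
$$\mathcal B(\varphi,\psi):=\av\varphi\av\psi-\av{\varphi(\psi_{\theta\theta}+\psi)}$$
is nonnegative, as one sees from Fourier series. Let $D:=\mathcal B(W,W)=p^2-q^2$. By \eqref{Weq}, $1/r$ is a decreasing function of $P$, so
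$$\mathcal B(W_{hh},W)=\av{r^{-1}(\av P-P)}\ge0.$$
Hence $D''\ge2\mathcal B(H,H)$. Also $(D')^2=4\mathcal B(W,H)^2\le4D\,\mathcal B(H,H)$. These inequalities show that $\sqrt D$ is convex. It vanishes at $h=0$. It does not vanish identically, since otherwise all $K_h$, and hence all $S_h$, would be disks centered at $0$. So $D\ge ch^2$ for large $h$, and Step 1 follows from \eqref{pq}.

\emph{Step 2: $qq''\le1$.}
Differentiating $q^2=\av{WP}$ gives
$$qq'=\av{HP},\qquad qq''+(q')^2=\av{P/r}+\av{H(H_{\theta\theta}+H)}.$$
Minkowski's inequality for the mixed area of $S_h$ and $K_h$ (see \cite{Sc}) states that
$$\av{HP}^2\ge\av{WP}\av{H(H_{\theta\theta}+H)}.$$
Therefore $qq''\le\av{P/r}\le1$. Minkowski's inequality is used in a similar way for the volumes of sections in \cite{JMSTX}.

\emph{Step 3: a lower bound for $p''$.}
Bonnesen's inequality \cite{Sc} states that $t^2-2pt+q^2\le0$ for every $t$ between the inradius and the circumradius of $K_h$. By symmetry these radii are $\min W$ and $\max W$. Hence
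$$\phi:=2pW-q^2\ge W^2,\qquad\text{and so}\quad W\le2p,\quad|W_\theta|\le2p,\quad\sqrt\phi\le2p.$$
Define $\sigma\ge0$ by $\av{\sqrt\phi}=(1+\sigma)p$. We have $\phi-W^2=D-(W-p)^2$, and $W=p$ at some angle. Within distance $\sqrt D/(4p)$ of this angle,
$$\sqrt\phi-W\ge\frac{3D/4}{4p}.$$
It follows that
\begin{equation}\label{sig}
\sigma\ge c\,(1-z^{-2})^{3/2}.
\end{equation}
By \eqref{Weq},
$$\av{\phi r}\le\av{\phi P}+\tfrac\pi2\av\phi\le pq^2+\pi p^2.$$
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{gage}
p''=\av{1/r}\ge\frac{\av{\sqrt\phi}^2}{\av{\phi r}}\ge\frac{(1+\sigma)^2p}{q^2+\pi p}.
\end{equation}

\emph{Step 4: conclusion.}
From Step 2, \eqref{gage} and \eqref{pq} we obtain, for large $h$,
\begin{equation}\label{wr}
(q^2z')'=p''q-pq''\ge z\Big(\frac{(1+\sigma)^2}{1+\pi z/q}-1\Big)\ge\sigma-\frac Ch.
\end{equation}
We first use only $\sigma\ge0$. Then $q^2z'\ge-C\log h$, so $z'\ge-C/h^2$. By Step 1, for large $h_0$ and all $h\ge h_0$,
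$$z(h)\ge1+\frac c{\log h_0}-\frac C{h_0}.$$
We fix $h_0$ so that the right hand side exceeds $1$. By \eqref{sig}, $\sigma$ is then bounded below by a positive constant. Now \eqref{wr} gives $q^2z'\ge ch$ for large $h$, so
$$z'\ge\frac c{h\log h}.$$
Thus $z\to\infty$. This contradicts \eqref{pq}, and Theorem \ref{T4} is proved.\qed

\medskip
By \eqref{rhomb} and \eqref{area}, the semi-axes satisfy $ab\le C\rho^2$. So Theorem \ref{T4} has the following consequence.

\begin{cor}\label{Cneedle}
Let $u$ be a symmetric translator which is not radial. After exchanging the two variables if necessary, there is a sequence $h_k\to\infty$ such that
$$a(h_k)/\rho(h_k)\to\infty,\qquad b(h_k)/\rho(h_k)\to0.$$
\end{cor}

\section{Proof of Theorem \ref{T3} (I)}

In this section we compare an arbitrary solution with the eccentric ones.

\begin{prop}\label{Prot}
Let $v$ be an entire solution, and let $\tilde v$ be a symmetric entire solution which is not radial. For all but finitely many rotations $O$ of the plane,
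$$D^2v(y)\ne D^2(\tilde v\circ O)(y)\quad\text{for every }y\in\R^2.$$
\end{prop}

\begin{proof}
We may assume that $v$ is normalized. Let $u$ and $\tilde u$ be the corresponding translators. Let $h_k$ be the sequence given by Corollary \ref{Cneedle} for $\tilde u$, and put $\rho_k:=\rho(h_k)$.

\emph{Step 1: the exceptional rotations.}
After passing to a subsequence, the sets
$$A_k:=\rho_k^{-1}\,\overline{S_{h_k}(u)}$$
converge locally in the Hausdorff sense to a closed convex set $A\ni0$. By \eqref{area}, $A$ has finite area. So the recession cone of $A$ is contained in a line.

We claim that the normal cone $N:=\{e:\ x\cdot e\le0\ \text{for all }x\in A\}$ is also contained in a line. Otherwise there is an arc $I$ whose closure lies in the interior of $N$. By \eqref{sector} there are $x_k\in A_k$ and $e_k\in I$ with $x_k\cdot e_k\ge c>0$. The points $x_k/\max\{1,|x_k|\}$ belong to $A_k$. Along a subsequence they converge to some $\xi\in A\setminus\{0\}$ with $\xi\cdot e\ge0$ for some $e\in\bar I$. This is impossible because $e$ is interior to $N$.

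Let $e$ be the direction of the long axis of the sections $S_{h_k}(\tilde u\circ O)$. For all but finitely many $O$, the vectors $\pm e$ are not recession directions of $A$, and $\pm e^\perp\notin N$. Fix such an $O$. We write $\tilde u$ and $\tilde v$ for the rotated functions, and we choose coordinates in which $e=e_1$.

\emph{Step 2: four crossings.}
Let $\hat u(x):=\tilde u(x-x_0)-c_0$ be any translate of $\tilde u$. We show that for large $k$
\begin{equation}\label{four}
\#\{x:\ u(x)=\hat u(x)=h_k\}\le4.
\end{equation}

Since $\pm e_2\notin N$, there is $d>0$ such that, for large $k$, the set $A_k$ contains points with $x_2>d$ and points with $x_2<-d$. Since $\pm e_1$ are not recession directions of $A$, there is $C_1$ such that
$$A_k\cap\{|x_2|\le d\}\subset\{|x_1|\le C_1\}\quad\text{for large }k.$$
Hence $\partial A_k\cap\{|x_2|\le d/2\}$ consists of two graphs over the $x_2$ variable. By convexity their Lipschitz constants are at most $4C_1/d$.

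The set $N_k:=\rho_k^{-1}\{\hat u\le h_k\}$ equals $\rho_k^{-1}\big(x_0+\overline{S_{h_k+c_0}(\tilde u)}\big)$. For large $k$,
$$\tfrac12S_{h_k}(\tilde u)\subset S_{h_k+c_0}(\tilde u)\subset2S_{h_k}(\tilde u).$$
So the center of $N_k$ tends to $0$, its horizontal semi-axis tends to $\infty$, and its vertical semi-axis tends to $0$. Thus $N_k\subset\{|x_2|\le d/2\}$ for large $k$. Moreover $\partial N_k\cap\{|x_1|\le C_1\}$ consists of two graphs over the $x_1$ variable, with Lipschitz constants tending to $0$.

Once the product of the Lipschitz constants is less than $1$, each of the first two graphs meets each of the last two at most once. This proves \eqref{four}.

\emph{Step 3: no second order contact.}
Suppose $D^2v(y_*)=D^2\tilde v(y_*)$. Add an affine function to $\tilde v$ so that the values and gradients also agree at $y_*$. The Legendre transform of the new function is a translate $\hat u$ of $\tilde u$. The difference $g:=u-\hat u$ and its first and second derivatives vanish at $x_*:=\nabla v(y_*)$.

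Fix $k$ so large that \eqref{four} holds and $x_*$ belongs to the bounded convex set
$$G:=\{u<h_k\}\cap\{\hat u<h_k\}.$$
Near $\overline G$ the function $g$ is analytic. Subtracting the two equations \eqref{eq}, we find that it solves a linear elliptic equation $a^{ij}g_{ij}+b^ig_i=0$ with smooth coefficients.

On $\partial G$ we have $\max\{u,\hat u\}=h_k$. So by \eqref{four}, $g$ has at most four zeros on $\partial G$. By the maximum principle every component of $\overline G\cap\{g\ne0\}$ meets $\partial G$. Hence there are at most four components.

On the other hand $g\not\equiv0$, and its lowest order Taylor term at $x_*$ has degree at least $3$. After a linear change of variables this term is a harmonic polynomial. So there are six short segments issuing from $x_*$, in cyclic order, on which $g$ is alternately positive and negative away from $x_*$. Suppose two of the positive segments lie in the same component. Then they can be completed to a Jordan curve through $x_*$ on which $g\ge0$. This curve encloses a piece of a negative segment, contrary to the maximum principle. The same argument applies to the negative segments. Thus there are at least six components, a contradiction.
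\end{proof}

Second order contact is stable under perturbation, and this lets us remove the exceptional rotations.

\begin{prop}\label{Pcont}
Let $v$ and $\tilde v$ be entire solutions. Assume that $\tilde v$ is a locally uniform limit of symmetric entire solutions $\tilde v_j$ which are not radial. If $D^2v(y_0)=D^2\tilde v(y_0)$ at some point $y_0$, then $v-\tilde v$ is affine.
\end{prop}

\begin{proof}
Suppose not. Subtract from the analytic function $v-\tilde v$ its tangent plane at $y_0$. The lowest order Taylor term $Q$ of the result has degree $n\ge3$ and satisfies
$$v^{ij}(y_0)Q_{ij}=0.$$
Then $\partial_1Q$ is a nonzero homogeneous solution of the same equation, of degree $n-1$. Its gradient vanishes only at the origin, where it has index $2-n\ne0$. Hence the vector field $\nabla\partial_1(v-\tilde v)$ has nonzero winding number on some small circle around $y_0$.

Using Proposition \ref{Prot}, choose rotations $O_j\to I$ such that the Hessians of $v$ and $\tilde v_j\circ O_j$ differ at every point. By (R1), $\tilde v_j\circ O_j\to\tilde v$ smoothly on compact sets. So for large $j$ the field $\nabla\partial_1(v-\tilde v_j\circ O_j)$ has a zero inside the circle. At this zero the two Hessians have the same first row. They are positive definite and have the same determinant, so they are equal. This contradicts the choice of $O_j$.
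\end{proof}

\section{Proof of Theorem \ref{T3} (II)}

It remains to construct symmetric solutions with a prescribed Hessian at the origin. As in \cite{JW}, we obtain them from Dirichlet problems in expanding domains.

Let $\mathcal S$ be the class of symmetric convex solutions of $\det D^2v=f$ of the following two kinds: entire solutions, and solutions in an ellipse which contains $[-1,1]^2$ in its interior, with constant boundary value. For $v\in\mathcal S$ we write $\Sigma_h:=\{v<h\}$, where in the second case $h$ is at most the boundary value.

\begin{lem}\label{Lcomp}
Let $v\in\mathcal S$.
\begin{enumerate}
\item[a)] Let $R\ge1$, and assume that $[-R,R]^2$ lies in the interior of the domain. Choose $i\in\{1,2\}$ for which $h_R:=v(Re_i)$ is smallest. Then
$$h_R\le C_R,\qquad C_R^{-1}h_R\le v_{ii}(0)\le C_Rh_R.$$
\item[b)] Assume $\Lambda^{-1}\le v_{11}(0)\le\Lambda$. Then both semi-axes of $\Sigma_h$ are at most $1+C(\Lambda)h$. If one of them is at most $R$, then $h\le C(R,\Lambda)$.
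\end{enumerate}
\end{lem}

\begin{proof}
a) Say $i=1$. The semi-axes of $\Sigma_{h_R}$ are $R$ and some $s\le R$. On this set $f$ is bounded above and below in terms of $R$. So (R2) gives $Rs\sim h_R$, with constants depending on $R$, and in particular $h_R\le C_R$. The function $v(Ry_1,sy_2)/h_R$ solves the equation with right hand side $(Rs/h_R)^2f(Ry_1,sy_2)$. The second part of (R2) applies to it and gives the bounds on $v_{11}(0)$.

b) Since $v_{11}(0)v_{22}(0)=1$, part a) gives $v(e_1),v(e_2)\ge c(\Lambda)$. The bound on the semi-axes $s_1,s_2$ of $\Sigma_h$ follows by convexity.

As in \eqref{polar}, $\nabla v(\Sigma_h)$ contains $h\Sigma_h^\circ$. It therefore contains the open rhombus with semi-axes $h/s_1$ and $h/s_2$. If $\min\{s_1,s_2\}\le R$, this gives
$$2h^2\le s_1s_2\,\mu(\Sigma_h)\le4R^2(1+Ch)\int_0^{1+Ch}(1+s^2)^{-\alpha/2}ds.$$
Since $\alpha>0$, the right hand side is $o(h^2)$ as $h\to\infty$. So $h\le C(R,\Lambda)$.
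\end{proof}

Apply part b) with $h=\max\{v(Re_1),v(Re_2)\}$. We find that
\begin{equation}\label{loc}
0\le v\le C(R,\Lambda)\quad\text{in }\{|y_1|+|y_2|\le R\},
\end{equation}
whenever this set lies in the domain and $\Lambda^{-1}\le v_{11}(0)\le\Lambda$.

\medskip
{\bf Existence.} Fix $\lambda>0$. For $j\ge2$ and $k\ge1$, solve $\det D^2v=f$ in the ellipse
$$\{y_1^2/k^2+y_2^2<j^2\}$$
with constant boundary data, choosing the constant so that $v(0)=0$. By uniqueness, $v\in\mathcal S$.

For fixed $j$, the quantity $\max\{v_{11}(0),v_{22}(0)\}$ is continuous in $k$ by (R1), and it equals $1$ for $k=1$. It is unbounded as $k\to\infty$. Otherwise Lemma \ref{Lcomp} b) would bound first the boundary value of $v$, and then the semi-axis $kj$. So this quantity takes the value $\max\{\lambda,1/\lambda\}$ for some $k$.

After exchanging the variables if necessary, we obtain $v\in\mathcal S$ whose domain contains $B_j$ and which satisfies $D^2v(0)=\mathrm{diag}(\lambda,1/\lambda)$. By \eqref{loc} and (R1), a subsequence converges as $j\to\infty$ to a symmetric entire solution with the same Hessian at $0$.

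\medskip
{\bf Uniqueness.} Take $\lambda_j\to\lambda$ with $\lambda_j\ne1$, and symmetric entire solutions $\tilde v_j$ with $D^2\tilde v_j(0)=\mathrm{diag}(\lambda_j,1/\lambda_j)$. They are not radial. By \eqref{loc} and (R1), a subsequence converges to a symmetric entire solution $v^\lambda$ with $D^2v^\lambda(0)=\mathrm{diag}(\lambda,1/\lambda)$. Proposition \ref{Pcont}, with $\tilde v=v^\lambda$ and $y_0=0$, shows that $v^\lambda$ is the only normalized entire solution with this Hessian at $0$. In particular $v^1$ is radial.

Continuity in $\lambda$ follows from uniqueness, \eqref{loc} and (R1). The last assertion of the theorem is Proposition \ref{Pcont} with $v=v^{\lambda'}$ and $\tilde v=v^\lambda$. This completes the proof of Theorem \ref{T3}, and hence of Theorem \ref{T1}.\qed

\section{Proof of Theorem \ref{T2}}

By Theorem \ref{T1} we may assume that $u$ is symmetric. Then $\Omega$ is convex and invariant under both coordinate reflections. It has infinite area by \eqref{push}, so it contains a line through the origin. Hence $\Omega$ is either the plane or a strip parallel to one of the axes. The second case occurs exactly when one of the semi-axes $a(h)$, $b(h)$ stays bounded. The constants in this section may depend on $u$.

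\medskip
{\bf Case 1:} $\alpha\in(0,1]$.

Suppose that $a(h)$ is bounded. Then $a\sim1$ for large $h$, and $b\to\infty$. Let
$$\delta:=a(2h)-a(h)>0.$$
The John ellipse $E$ of $S_h$ is centered at $0$, and $2hE^\circ\subset4hS_h^\circ$. So \eqref{vol} gives, for large $h$,
$$2ab\le16\,\mu\big(\{|y_1|\le4h/a,\ |y_2|\le4h/b\}\big)\le C\,\frac hb\,h^{1-\alpha}\log h.$$
That is,
\begin{equation}\label{bup}
b^2\le Ch^{2-\alpha}\log h.
\end{equation}

Let $t:=h/(4\delta)$, and consider
$$\Pi:=\{t<|y_1|<2t,\ |y_2|<h/(4b)\}.$$
Since $b(2h)\le2b$, for $y\in\Pi$ and $x\in\partial S_{2h}$ we have
$$x\cdot y-u(x)\le|y_1|(a+\delta)+2b|y_2|-2h<|y_1|a-h.$$
The right hand side is the value of $x\cdot y-u(x)$ at one of the points $(\pm a,0)\in S_{2h}$. Hence
$$\Pi\subset\nabla u\big(S_{2h}\cap\{|u_1|>t\}\big).$$
On each horizontal chord of $S_{2h}$ we have $\int|u_1|\,dx_1\le4h$. So $S_{2h}\cap\{|u_1|>t\}$ has area at most $16hb/t$. For large $h$ we have $t\ge1$ and $t\ge h/(4b)$, so $f\ge ct^{-\alpha}$ in $\Pi$. By \eqref{push},
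$$c\,t^{1-\alpha}\,\frac hb\le\mu(\Pi)\le\frac{16hb}t,\qquad\text{that is,}\quad t^{2-\alpha}\le Cb^2.$$
With \eqref{bup} this gives $\delta^{-(2-\alpha)}\le C\log h$. Since $2-\alpha\ge1$,
$$a(2h)-a(h)\ge c/\log h.$$
Summing over $h=2^k$ shows that $a$ is unbounded, a contradiction. The same argument applies to $b$, and part i) is proved.

\medskip
{\bf Case 2:} $\alpha\in(1,2]$.

We first show that $\Omega$ is a strip when $u$ is not radial. The next lemma is our analogue of \cite[Lemma 3.2]{SZ}: once the ratio of the axes is small, it improves by a fixed factor at a suitable later height.

\begin{lem}\label{Lstep}
Let $h\ge1$, and assume that $\varepsilon:=a(h)/b(h)\le1/2$. Let $h'>h$ be the first height at which one of the two semi-axes has doubled, and put $\delta:=1-a(h)/a(h')$. Then
$$\delta^4\le C\varepsilon^\kappa,\qquad\kappa:=\frac{\alpha-1}2.$$
\end{lem}

\begin{proof}
Write $a,b$ and $a',b'$ for the semi-axes at the heights $h$ and $h'$. Note that $\delta\le1/2$ and $a'\le b'$. Consider the rectangle
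$$V:=[a,\,a+\delta a'/2]\times[-\delta b'/4,\,\delta b'/4],\qquad|V|=\delta^2a'b'/4.$$
By \eqref{rhomb}, for $x\in V$ the points $x\pm\frac{\delta b'}4e_2$ lie in $\overline{S_{h'}}$. Hence
$$|u_2|\le T:=\frac{4h'}{\delta b'}\quad\text{in }V.$$
For $x\in V$ we also have $u(x)\ge u(x_1,0)\ge h=u(0,\pm b)$. By convexity,
$$b|u_2|\le x\cdot\nabla u\le2a\,u_1+\tfrac b4|u_2|,\qquad\text{so}\quad|u_2|\le3\varepsilon u_1.$$
Using \eqref{push} and $\alpha>1$, we obtain
$$|V|\le\mu\big(\{|y_2|\le\min\{T,3\varepsilon y_1\}\}\big)\le C\int_0^T(1+s/\varepsilon)^{1-\alpha}ds\le C\varepsilon^\kappa m(1+T).$$
In the last step we bounded the integrand by $(s/\varepsilon)^{-\kappa}$ for $s\le1$, and by $\varepsilon^\kappa s^{1-\alpha}$ for $s\ge1$.

By convexity $h'/b'\ge1/b(1)$. Also $S_{h'}\subset B_{2b'}$. So \eqref{doub} and \eqref{low} give
$$m(1+T)\le C\delta^{-2}m\Big(\frac{h'}{2b'}\Big)\le C\delta^{-2}|S_{h'}|\le C\delta^{-2}a'b'.$$
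The lemma follows from the last two estimates.
\end{proof}

Suppose $u$ is not radial. By Corollary \ref{Cneedle}, after exchanging the variables if necessary, there is $h_0\ge1$ for which $\varepsilon_0:=a(h_0)/b(h_0)$ is as small as we like. Lemma \ref{Lstep} then gives $\delta\le1/4$. So it is $b$ that doubles, and the ratio of the semi-axes at the new height is at most $\frac23\varepsilon_0$.

Iterating, we obtain heights $h_k$ with
$$b(h_k)=2^kb(h_0),\qquad1-\frac{a(h_k)}{a(h_{k+1})}\le\min\Big\{\frac14,\ C\Big(\frac23\Big)^{k\kappa/4}\Big\}.$$
Thus $h_k\to\infty$ while $a(h_k)$ stays bounded. So $\Omega$ is a strip.

It remains to show that each width occurs exactly once. The domain of the translator dual to $v^\lambda$ meets the $x_1$ axis in the interval $(-\omega(\lambda),\omega(\lambda))$, where
$$\omega(\lambda):=\int_0^\infty v^\lambda_{11}(s,0)\,ds\in(0,\infty].$$
By symmetry it meets the $x_2$ axis in $(-\omega(1/\lambda),\omega(1/\lambda))$.

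On the $y_1$ axis the Hessians of all the $v^\lambda$ are diagonal and have the same determinant. By the last assertion of Theorem \ref{T3}, the ordering of $v^\lambda_{11}$ at the origin persists along the axis. So $v^\lambda_{11}(s,0)$ is strictly increasing in $\lambda$ for each $s$. It is also continuous in $\lambda$.

Since $\omega(1)=\infty$, we get $\omega(\lambda)=\infty$ for $\lambda\ge1$. For $\lambda<1$ the domain is a strip, so $\omega(\lambda)<\infty$. Hence $\omega$ is strictly increasing on $(0,1)$. It is continuous there by dominated convergence, and it tends to $\infty$ as $\lambda\uparrow1$ by monotone convergence.

Finally let $\lambda\to0$, and fix $R\ge1$. Since $v^\lambda_{22}(0)\to\infty$, the index in Lemma \ref{Lcomp} a) is $i=1$ for small $\lambda$. Thus $v^\lambda(Re_1)\le C_R\lambda$, and by convexity $v^\lambda_1(R/2,0)\to0$. Therefore
$$\limsup_{\lambda\to0}\omega(\lambda)\le\int_{R/2}^\infty v^{1/2}_{11}(s,0)\,ds,$$
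and the right hand side tends to $0$ as $R\to\infty$. So $\omega:(0,1)\to(0,\infty)$ is a bijection.

Every translator other than the bowl is a rigid motion of the one dual to $v^\lambda$ for some $\lambda<1$. Its domain is a strip of width $2\omega(\lambda)$. Two translators over the same strip therefore have the same $\lambda$, and by symmetry they differ by a translation. This proves part ii).\qed

\begin{thebibliography}{JMSTX}
\bibitem[CCK]{CCK} B. Choi, K. Choi and S. Kim, \emph{Translating surfaces under flows by sub-affine-critical powers of Gauss curvature}, arXiv:2104.13186.
\bibitem[CDL]{CDL} K. Choi, P. Daskalopoulos and K.-A. Lee, \emph{Translating solutions to the Gauss curvature flow with flat sides}, Anal. PDE 14 (2021).
\bibitem[DS]{DS} P. Daskalopoulos and O. Savin, \emph{On Monge--Amp\`ere equations with homogeneous right-hand sides}, Comm. Pure Appl. Math. 62 (2009).
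\bibitem[F]{F} A. Figalli, \emph{The Monge--Amp\`ere equation and its applications}, EMS, Z\"urich, 2017.
\bibitem[G1]{G1} M. Gage, \emph{An isoperimetric inequality with applications to curve shortening}, Duke Math. J. 50 (1983).
\bibitem[G2]{G2} M. Gage, \emph{Curve shortening makes convex curves circular}, Invent. Math. 76 (1984).
\bibitem[GM]{GM} J. A. G\'alvez and P. Mira, \emph{Uniqueness of immersed spheres in three-manifolds}, J. Differential Geom. 116 (2020).
\bibitem[HIMW]{HIMW} D. Hoffman, T. Ilmanen, F. Mart\'in and B. White, \emph{Graphical translators for mean curvature flow}, Calc. Var. Partial Differential Equations 58 (2019).
\bibitem[J]{J} K. J\"orgens, \emph{\"Uber die L\"osungen der Differentialgleichung $rt-s^2=1$}, Math. Ann. 127 (1954).
\bibitem[JMSTX]{JMSTX} T. Jin, C. Mooney, A. Sen, X. Tu and J. Xiong, \emph{Global classification and local asymptotics for a Monge--Amp\`ere obstacle problem}, arXiv:2611.29855.
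\bibitem[JW]{JW} H. Jian and X.-J. Wang, \emph{Existence of entire solutions to the Monge--Amp\`ere equation}, Amer. J. Math. 136 (2014).
\bibitem[R]{R} R. T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.
\bibitem[Sc]{Sc} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.
\bibitem[SZ]{SZ} O. Savin and Q. Zhang, \emph{Boundary regularity for Monge--Amp\`ere equations with unbounded right hand side}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 20 (2020); arXiv:1803.10304.
\bibitem[U]{U} J. Urbas, \emph{Complete noncompact self-similar solutions of Gauss curvature flows I. Positive powers}, Math. Ann. 311 (1998).
\bibitem[W]{W} X.-J. Wang, \emph{Convex solutions to the mean curvature flow}, Ann. of Math. 173 (2011).
\end{thebibliography}

\end{document}
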